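\documentclass[11pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\Gr}{\mathrm{Gr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The Lyapunov Spectrum of the\\ Continuum Directed Random Polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute all Lyapunov exponents of the stochastic heat equation with multiplicative space-time white noise on a circle of length $L$, that is, of the transfer operator of the continuum directed random polymer on a cylinder. At inverse temperature $\beta$ the $n$th exponent equals its value at $\beta=0$ minus $(2n-1)\beta^2/(2L)+\beta^4/24$, for periodic and for all twisted boundary conditions. In particular we obtain the quenched free energy of any number of non-intersecting continuum polymers. At positive density this proves the replica formula of Emig and Kardar for a lattice of lines in a random plane. The main ingredient is an explicit stationary measure, carried by the totally positive Grassmannian, for non-intersecting semi-discrete polymers on a ring.
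\end{abstract}

\section{Introduction}

Vortex lines in a superconducting film, steps on a crystal surface and domain walls in an adsorbed layer are directed lines that occur in large numbers, cannot cross, and are pinned by a common set of impurities. One such line is a directed polymer. Its natural continuum model in dimension $1$+$1$ is the continuum directed random polymer of Alberts, Khanin and Quastel \cite{AKQ}, whose weights come from the stochastic heat equation
\begin{align}\label{SHE}
\partial_t \mZ=\tfrac12\partial_x^2\mZ+\beta W\mZ
\end{align}
with space-time white noise $W$. When space is a circle of length $L$, solving \eqref{SHE} for a time $t$ defines a random compact operator, the transfer operator of the polymer. Its singular values have deterministic exponential rates $\lambda_1\geq\lambda_2\geq\cdots$, the \textbf{Lyapunov exponents}. They describe the long-time behavior of the model at three levels:
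\begin{itemize}
\item $\lambda_1$ is the free energy of one polymer,
\item $\lambda_1-\lambda_2$ is the rate at which the polymer forgets its starting point, and at which solutions of the Kardar-Parisi-Zhang (KPZ) equation synchronize,
\item with a suitable sign in the boundary condition, $\lambda_1+\cdots+\lambda_k$ is the free energy of $k$ non-intersecting polymers.
\end{itemize}

In this paper we determine the whole spectrum. If $\lambda_n^0$ is the $n$th exponent of the heat equation without noise, then for all $\beta$, $L$ and $n$
\begin{align}\label{spectrum}
\lambda_n=\lambda_n^0-\frac{(2n-1)\beta^2}{2L}-\frac{\beta^4}{24}.
\end{align}
For periodic solutions $\lambda_n^0=-2\pi^2\lfloor n/2\rfloor^2/L^2$, and the formula holds equally under any twisted boundary condition $\mZ(t,x+L)=\zeta\mZ(t,x)$. The free energy of $k$ non-intersecting continuum polymers turns out to be
\begin{align}\label{free_energy}
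\Lambda_k=-\frac{\pi^2(k^3-k)}{6L^2}-\frac{\beta^2k^2}{2L}-\frac{\beta^4k}{24}.
\end{align}

The periodic case $n=1$ of \eqref{spectrum} is known \cite{BD,GK}. It rests on the invariance of the Brownian bridge under the KPZ equation. Exponential synchronization is also known \cite{Sinai,Rosati}, without the value of the rate, and we are not aware of a formula for any exponent beyond the first. Exact spectra of random matrix products usually come from rotation invariance, as in \cite{Newman}, and \eqref{SHE} has no such symmetry in function space. On the physical side, Kardar and Nelson \cite{KN} predicted that disorder changes the energy of a dilute line lattice from cubic to quadratic in the density. Kardar \cite{Kardar} attacked the problem with the replica Bethe ansatz, and Emig and Kardar \cite{EK} obtained by that non-rigorous method the limit of \eqref{free_energy} at fixed density $k/L$. Non-intersecting continuum polymers on the line were constructed by O'Connell and Warren \cite{OW}, and stationary states for them were found by Barraquand and Le Doussal \cite{BLD}. Many-path asymptotics in integrable lattice models are studied in \cite{JO,DVP}.

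The proof uses no replicas. We first consider $k$ solutions of the O'Connell-Yor equation \cite{OY} on a ring of $N$ sites. Their span is a diffusion on a Grassmannian, and we find its stationary measure. The logarithm of the density is a function known in another context: it is the superpotential of Marsh and Rietsch \cite{MR} from the mirror symmetry of Grassmannians. Superpotentials of flag varieties entered polymer theory through the work of O'Connell \cite{OC}. The differential equation and contour integral that we derive for the normalizing constant have counterparts in \cite{MR,BCK,OSZ}, but we obtain them directly from stationarity. Letting $N\to\infty$ gives \eqref{free_energy}. A Lee-Yang property of the winding number then lets us continue analytically in $\zeta$, which yields \eqref{spectrum}. Apart from textbook results, the only outside input is a Gaussian convexity theorem of Chen \cite{Chen}.

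Section 2 explains the link between exterior powers and non-intersecting paths, and introduces the semi-discrete model. Section 3 collects what we need about the stochastic heat equation. The theorems are stated precisely and proved in Section 4. Section 5 treats positive density and synchronization, and ends with a formal description of the stationary measure in the continuum.

\section{Heuristics and Motivation}

\subsection{A Heuristic Description of Non-Intersecting Polymers}

Formally, the partition function of $k$ polymers is the expectation of the Wick exponential of $\beta\sum_i\int_0^tW(r,X^i_r)\,dr$ over $k$ Brownian paths on the circle, restricted to the event that they do not meet. On the line the Karlin-McGregor argument turns this into a determinant of one-path partition functions. On the circle, a path that crosses the origin permutes the labels cyclically, and a $k$-cycle has sign
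\begin{align*}
\sigma=(-1)^{k-1}.
\end{align*}
Giving each crossing the weight $\sigma$ cancels this sign. So the $k$-path transfer operator should be the $k$th exterior power of the one-path operator with twist $\zeta=\sigma$. As in \cite{OW} we take this as the definition. Theorem \ref{properties} shows that it is a limit of genuine sums over non-intersecting paths.

Two of the three terms in \eqref{free_energy} are easy to guess. The first is minus the ground state energy of $k$ free fermions. It\^o's formula adds $-\tfrac12\beta^2\int\rho^2$, where $\rho$ is the random density of the endpoints, and replacing $\rho$ by its value $k/L$ at $\beta=0$ gives the second term. The content of \eqref{free_energy} is that the expansion in $\beta^2$ stops one order later, with a coefficient that is exactly linear in $k$.

\subsection{Semi-Discrete Polymers on a Ring}\label{sec:lattice}

Fix $k\geq1$, $N\geq2k+2$, $\nu>0$ and $\zeta\in\C\setminus\{0\}$. Let $B_j$, $j\in\Z/N\Z$, be independent Brownian motions, and consider the It\^o equations
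\begin{align}\label{lattice}
dv_j=v_{j+1}\,dt+\nu^{-1/2}v_j\,dB_j,\qquad v_{j+N}=\zeta v_j,\qquad j\in\Z.
\end{align}
We run $k$ solutions at once, so that each $v_j$ is a column vector of length $k$. For $I=\{i_1<\dots<i_k\}\subset\{0,\dots,N-1\}$ put $\Delta_I=\det(v_{i_1},\dots,v_{i_k})$.

Suppose that $\zeta=\sigma$. Replacing $i_1$ by $i_1+N$ and reordering leaves the determinant unchanged. Hence $I$ may be viewed as a subset of $\Z/N\Z$, and $\Delta_I$ may be computed from any increasing representatives lying in one period. Different columns have independent noises, so
\begin{align}\label{minors}
d\Delta_I=(\sA\Delta)_I\,dt+\nu^{-1/2}\Delta_I\sum_{i\in I}dB_i,\qquad
(\sA\Delta)_I=\sum_{i\in I,\ i+1\notin I}\Delta_{I\setminus\{i\}\cup\{i+1\}}.
\end{align}
By the Feynman-Kac formula, each entry of the propagator of \eqref{minors} is an integral, over $k$ non-intersecting jump paths, of the exponential of a Gaussian variable. In particular it is positive. If instead $\zeta=\sigma e^\theta$, each jump between the sites $0$ and $N-1$ receives the additional weight $e^\theta$.

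The matrix $\sA$ is normal. Its eigenvectors are the determinants $\det[e^{i\pi m_aj_b/N}]$, where $m_1,\dots,m_k$ are distinct integers in $(-N,N]$ with the parity of $k-1$, and its eigenvalues are the sums $\sum_ae^{i\pi m_a/N}$. The largest real part is attained only at
\begin{align*}
m_a^*=k+1-2a,\qquad a=1,\dots,k.
\end{align*}
The corresponding eigenvalue is $\alpha=\sum_a\cos(\pi m_a^*/N)$, and its eigenvector $\varphi^N$ is a multiple of the positive function $\prod_{a<b}\sin(\pi(j_b-j_a)/N)$. Note that $\sum_a(m_a^*)^2=(k^3-k)/3$.

\section{The Stochastic Heat Equation on a Circle}

\subsection{Twisted Boundary Conditions}

Let $W$ be white noise on $[0,\infty)\times[0,L)$, extended periodically in space. Let $\varrho$ be the heat kernel, and put $\varrho^\zeta(t,x)=\sum_{n\in\Z}\zeta^n\varrho(t,x-nL)$. As in \cite{AKQ}, the fundamental solution of \eqref{SHE} with twist $\zeta$ is defined by the Wiener chaos series
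\begin{align}\label{chaos}
\mZ^\zeta(r,y;t,x)=\sum_{n\geq0}\beta^n\int\prod_{i=0}^n\varrho^\zeta(t_{i+1}-t_i,x_{i+1}-x_i)\prod_{i=1}^nW(dt_i\,dx_i).
\end{align}
The integral is over $r<t_1<\dots<t_n<t$ and $x_i\in[0,L)$, with $(t_0,x_0)=(r,y)$ and $(t_{n+1},x_{n+1})=(t,x)$. Let $T^\zeta_{r,t}$ be the operator on $L^2[0,L)$ with this kernel. Its $k$th exterior power $K^\zeta_{r,t}$ acts on $L^2(\mC)$, where $\mC=\{0\leq x_1<\dots<x_k<L\}$, and has kernel $\det[\mZ^\zeta(r,y_j;t,x_i)]$. We omit $r$ when it is zero.

The operator norm $\|K_t^\zeta\|$ is the product of the $k$ largest singular values of $T^\zeta_t$, and the exponents are defined by
\begin{align}\label{exponents}
\lambda_1+\dots+\lambda_k=\lim_{t\to\infty}\frac1t\log\|K^\zeta_t\|.
\end{align}
Here $t$ runs through the multiples of a fixed time step. By Kingman's theorem and Theorem \ref{properties} below, the limit exists almost surely and equals $\inf_t t^{-1}\E\log\|K_t^\zeta\|$, whatever the step. Diffusive rescaling turns $(\beta,L)$ into $(\beta\sqrt L,1)$ and multiplies the exponents by $L^2$, which is consistent with \eqref{spectrum} and \eqref{free_energy}. \emph{In all proofs we therefore take $L=1$, $\beta>0$ and integer times.}

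\subsection{Approximation and Properties of Solutions}

Let $N$ be a power of two. We place the lattice model in a moving frame, with cells $[j/N,(j+1)/N)+Nt$ for $j\in\Z$. Let $B_j(t)$ be $\sqrt N$ times the white noise swept out by cell $j$ up to time $t$. These are $N$ independent Brownian motions. Consider
\begin{align}\label{scaled_lattice}
du_j=N^2(u_{j+1}-u_j)\,dt+\beta\sqrt N\,u_j\,dB_j,\qquad u_{j+N}=\zeta u_j.
\end{align}
Then $e^{N^2t}u(t)$ is a solution of \eqref{lattice} at time $N^2t$, with $\nu=N/\beta^2$. Let $T^{\zeta,N}_{r,t}$ be the operator that averages a function over the cells at time $r$, solves \eqref{scaled_lattice}, and returns the resulting step function at time $t$. Let $K^{\zeta,N}_{r,t}$ be its $k$th exterior power. At integer times the frame has made an even number of full turns, so $K^{\sigma,N}_t$ is $e^{-kN^2t}$ times the propagator of \eqref{minors}, acting on step functions.

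\begin{theorem}\label{properties}
Fix an integer $t\geq1$, a number $p<\infty$ and a compact set of twists. Then:
\begin{enumerate}[i.]
\item \textbf{moments:} if either variable of the kernel of $T^\zeta_t$ or $T_t^{\zeta,N}$ is fixed, the $L^2$ norm in the other variable has a $p$th moment that is bounded uniformly in that point, in $\zeta$ and in $N$. The same holds for $K_t^\zeta$ and $K_t^{\zeta,N}$;
\item \textbf{convergence:} $T_t^\zeta$ has a version that is holomorphic in $\zeta$, and $\E\sup_\zeta\|T^{\zeta,N}_t-T^\zeta_t\|_{HS}^p\to0$ in the Hilbert-Schmidt norm;
\item \textbf{Chapman-Kolmogorov:} $T^\zeta_t=T^\zeta_{t-1,t}\cdots T^\zeta_{0,1}$, with independent and identically distributed factors;
\item \textbf{shear invariance:} for real $\theta$, the operator $K_t^{\sigma e^\theta}$ has the law of $e^{k\theta^2t/2}M_\theta R_{\theta t}K^\sigma_tM_{-\theta}$. Here $M_\theta$ is multiplication by $e^{\theta(x_1+\dots+x_k)}$, and $R_a$ rotates configurations of $k$ points by $a$.
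\end{enumerate}
\end{theorem}

\begin{proof}
Iterating the variation of constants formula shows that the kernel of $T^{\zeta,N}$ is the series \eqref{chaos} with $\varrho^\zeta$ replaced by
\begin{align*}
p^N(r,y;t,x)=N\sum_{n\in\Z}\zeta^n\operatorname{P}\big(\mathrm{Poisson}(N^2(t-r))=j(r,y+n)-j(t,x)\big),
\end{align*}
where $j(t,x)$ labels the cell containing $x$ at time $t$. Poisson distributions are unimodal and remain Poisson under exponential tilting. The local limit theorem therefore gives $p^N\to\varrho^\zeta$ pointwise and, for bounded $t-r$,
\begin{align*}
|p^N|\leq C(t-r)^{-1/2},\qquad\int_0^1|p^N|\,dx+\int_0^1|p^N|\,dy\leq C.
\end{align*}
With one endpoint fixed and the other integrated, the $n$th term of the series thus has second moment at most
\begin{align*}
C^{n+1}\int_{0<t_1<\dots<t_n<t}\prod_{i=0}^n(t_{i+1}-t_i)^{-1/2}\,dt_1\cdots dt_n\leq\frac{C_1^{n+1}}{\Gamma(\frac{n+1}2)}.
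\end{align*}
Hypercontractivity bounds its $L^p$ norm by $(p-1)^{n/2}$ times its $L^2$ norm, which proves (i) for $T$. Hadamard's and H\"older's inequalities give (i) for $K$.

Dominated convergence gives (ii) for each fixed $\zeta$. Since $T_t^{\zeta,N}$ is holomorphic and the moment bounds are locally uniform, Cauchy's estimates supply the supremum and the holomorphic version. Property (iii) holds for $T^{\zeta,N}$ and passes to the limit. For (iv), substitute $\mZ(t,x)=e^{\theta x+\theta^2t/2}Y(t,x+\theta t)$ in \eqref{chaos}. Then $Y$ is the solution with twist $\sigma$ and noise $W(t,x-\theta t)$, which is again a white noise.
\end{proof}

In particular the kernel of $K^\sigma_t$ is non-negative. To bound partition functions from below we use the following theorem of Chen \cite{Chen}. If $F$ is a convex function of a finite-dimensional standard Gaussian vector and has all exponential moments, then
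\begin{align*}
\Phi(q)=q^{-1}\log\E e^{qF},\qquad\Phi(0)=\E F,
\end{align*}
is convex on $\R$.

\begin{lemma}\label{gaussian}
Let $X_a$ be a measurable centered Gaussian process with bounded variances, let $\mu$ be a finite non-zero measure, and put $Z=\int e^{X_a}\mu(da)$. Then
\begin{align*}
\E\log Z\geq2\log\E Z-\tfrac12\log\E Z^2,\qquad\E Z^{-1}\leq\frac{\E Z^2}{(\E Z)^3}.
\end{align*}
\end{lemma}

\begin{proof}
In finite dimensions $F=\log Z$ is convex and Lipschitz. The two claims are then $\Phi(0)\geq2\Phi(1)-\Phi(2)$ and $\Phi(-1)\geq3\Phi(1)-2\Phi(2)$. In general, the conditional expectations of $Z$ given finitely many Gaussian coordinates have the same form, the same mean and a smaller second moment, and they converge to $Z$. The second inequality passes to the limit by Fatou's lemma. It also makes the logarithms uniformly integrable, which gives the first.
\end{proof}

\section{The Free Energy and the Lyapunov Spectrum}

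\subsection{The Stationary Measure}

In this subsection and the next, $\zeta=\sigma$ and the solutions of \eqref{lattice} are real. Their span is a point of the Grassmannian $\Gr$ of $k$-planes in $\R^N$. Let $\Gr_+$ be the open set on which the minors $\Delta_I$ are non-zero and have a common sign, which we take to be positive. By \eqref{minors} the dynamics preserves $\Gr_+$.

The consecutive minors $D_j=\det(v_{j-k+1},\dots,v_j)$ play a special role. By Cramer's rule
\begin{align}\label{recurrence}
v_{j+1}=\sum_{a=1}^k(-1)^{a-1}c_a(j)\,v_{j+1-a},\qquad c_a(j)=\frac{\Delta_{\{j-k+1,\dots,j+1\}\setminus\{j+1-a\}}}{D_j}.
\end{align}
Set $c_{k+1}=0$ and define
\begin{align*}
U_j=c_1(j),\qquad U=\sum_{j\in\Z/N\Z}U_j.
\end{align*}
Expanding $v_{j+2}$ by two applications of \eqref{recurrence}, and comparing with Cramer's rule, gives
\begin{align}\label{two_step}
\Delta_{\{j-k+1,\dots,j,j+2\}\setminus\{j+1-a\}}=\big(U_{j+1}c_a(j)-c_{a+1}(j+1)\big)D_j.
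\end{align}

The measure $dv/\prod_j|D_j|$ on real $k\times N$ matrices is invariant under $GL_k$. Dividing out Haar measure leaves a measure $\omega$ on $\Gr$. If the minors are normalized by $\sum_I\Delta_I^2=1$, then $\omega$ has density $1/\prod_j|D_j|$ with respect to the rotation invariant measure. Put
\begin{align*}
\mI(\nu)=\int_{\Gr_+}e^{-\nu U}d\omega.
\end{align*}

\begin{theorem}\label{stationary}
The integral $\mI(\nu)$ is finite, and $\mI(\nu)^{-1}e^{-\nu U}\omega$, restricted to $\Gr_+$, is a stationary probability measure for the span of the solutions of \eqref{lattice}. The top Lyapunov exponent of \eqref{minors} is
\begin{align}\label{gamma}
\gamma=-\frac{\mI'(\nu)}{N\,\mI(\nu)}-\frac k{2\nu}.
\end{align}
\end{theorem}

\begin{proof}
Lemma \ref{boundary} below shows that at the boundary of $\Gr_+$ the number $\delta=\min_jD_j$ tends to zero, and that $U$ grows at least like a power of $1/\delta$. Hence any polynomial in the normalized $\Delta_I$ and $1/D_j$, multiplied by $e^{-\nu U}$ and extended by zero, is smooth on the compact manifold $\Gr$. This proves finiteness and justifies every integration by parts in this subsection and the next.

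Let $V$ be the vector field $\dot v_j=v_{j+1}$, and let $H_i$ be the vector field that dilates column $i$. The Stratonovich correction in \eqref{lattice} dilates all columns equally, so the span is a diffusion on $\Gr$ with generator
\begin{align*}
\mL=V+\frac1{2\nu}\sum_iH_i^2.
\end{align*}
A linear vector field $X$ with $N\times N$ matrix $a$ has $\omega$-divergence $k\operatorname{tr}a-\sum_jX\log|D_j|$. Each column occurs in $k$ of the $D_j$, and $VD_j=U_jD_j$. Therefore
\begin{align*}
\operatorname{div}H_i=0,\qquad\operatorname{div}V=-U.
\end{align*}
Next, $U_j$ has degree $1$ in column $j+1$, degree $-1$ in column $j$ and degree $0$ in the others, so
\begin{align}\label{HU}
H_iU=U_{i-1}-U_i,\qquad H_i^2U=U_{i-1}+U_i.
\end{align}
Finally, apply $V$ to $U_jD_j=\Delta_{\{j-k+1,\dots,j-1,j+1\}}$. Only the last two columns contribute, and \eqref{two_step} with $a=1$ gives
\begin{align*}
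V(U_jD_j)=\big(U_{j+1}U_j-c_2(j+1)+c_2(j)\big)D_j.
\end{align*}
The terms with $c_2$ telescope around the ring, which leaves
\begin{align*}
VU=\sum_j(U_{j+1}U_j-U_j^2)=-\tfrac12\sum_j(U_{j-1}-U_j)^2.
\end{align*}
Combining these identities, the adjoint of $\mL$ with respect to $\omega$ satisfies
\begin{align*}
e^{\nu U}\mL^*e^{-\nu U}=\nu VU+U+\frac\nu2\sum_i(U_{i-1}-U_i)^2-U=0.
\end{align*}
The semigroup preserves smooth functions on $\Gr$, so this proves stationarity.

By \eqref{minors}, $\log D_j$ is a martingale plus the integral of $U_j-k/(2\nu)$. Start from the stationary measure, under which the logarithms of all ratios of minors are integrable by Lemma \ref{boundary}. Averaging over $j$ gives
\begin{align*}
\E\log\frac{|\Delta(t)|}{|\Delta(0)|}=t\Big(\frac{\E U}N-\frac k{2\nu}\Big).
\end{align*}
The propagator has non-negative entries, so its norm lies between $|\Delta(t)|/|\Delta(0)|$ and $|\Delta(t)|/\min_I\Delta_I(0)$. Since $\E U=-\mI'/\mI$, this proves \eqref{gamma}.
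\end{proof}

\begin{lemma}\label{boundary}
Normalize a point of $\Gr_+$ by $\max_I\Delta_I=1$, and let $\delta=\min_jD_j$. There is a constant $C=C(k,N)$ such that
\begin{align*}
\delta\geq(2+U)^{-C},\qquad\min_I\Delta_I\geq\delta^C.
\end{align*}
\end{lemma}

\begin{proof}
The left side of \eqref{two_step} is positive, so $c_{a+1}(j+1)\leq Uc_a(j)$ and hence $c_a(j)\leq U^a$. Iterating \eqref{recurrence} once around the ring expresses every column in the basis $v_{j-k+1},\dots,v_j$, with coefficients bounded by a power of $2+U$. Thus $\Delta_I\leq(2+U)^CD_j$ for all $I$ and $j$, which is the first claim.

For the second, represent $I$ by integers with minimum $a$ and maximum $c$, where $d:=c+1<a+N$. If $I$ is an interval there is nothing to prove. Otherwise choose $b\notin I$ between $a$ and $c$, and let $S=I\setminus\{a,c\}$. The Pl\"ucker relation
\begin{align*}
\Delta_{Sac}\Delta_{Sbd}=\Delta_{Sab}\Delta_{Scd}+\Delta_{Sad}\Delta_{Sbc}
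\end{align*}
gives $\Delta_I\geq\Delta_{Sab}\Delta_{Scd}$. The set $Sab$ has smaller diameter than $I$. The set $Scd$ has either smaller diameter, or the same diameter and a shorter initial run of consecutive integers. Induction on these two quantities finishes the proof.
\end{proof}

\subsection{The Normalizing Constant}

By \eqref{gamma} the free energy is determined by $\mI(\nu)$, an integral of dimension $k(N-k)$. Stationarity reduces it to one of dimension $k$. For $\kappa>0$ define
\begin{align*}
\Xi(\nu)&=\int_{\R^k}\prod_{a=1}^k\Gamma(\kappa+iy_a)^N\nu^{-N(\kappa+iy_a)}\,S(y)\,dy,\\
S(y)&=\prod_{a<b}(y_a-y_b)\sinh\pi(y_a-y_b).
\end{align*}
The integral converges because $N>2(k-1)$, and by Cauchy's theorem it does not depend on $\kappa$.

\begin{theorem}\label{integral}
The function $\Xi$ is a constant multiple of $\mI$. If $k$ and $\beta$ are fixed, $\nu=N/\beta^2$ and $N\to\infty$, then
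\begin{align*}
N^2(\gamma-k)\to\Lambda_k=-\frac{\pi^2(k^3-k)}6-\frac{\beta^2k^2}2-\frac{\beta^4k}{24}.
\end{align*}
\end{theorem}

\begin{proof}
We first derive a linear differential equation. Let $I_0=\{0,\dots,k-1\}$, and let $s(I)$ be the sum of the elements of $I\subset\{0,\dots,N-1\}$. Put
\begin{align*}
f_I=\Delta_I/\Delta_{I_0},\qquad J_I(\nu)=\int_{\Gr_+}f_I\,e^{-\nu U}d\omega,
\end{align*}
so that $J_{I_0}=\mI$. Fix $I$ and let $e_i=\mathbf 1\{i\in I\}-\mathbf 1\{i\in I_0\}$. Then $H_if_I=e_if_I$ and $\sum_ie_i^2=2\sum_{i\geq k}e_i$, so
\begin{align}\label{Lf}
\mL f_I=(\sA f)_I-U_{k-1}f_I+\nu^{-1}\sum_{i\geq k}e_if_I.
\end{align}
Define $w_j=\nu J_I^{-1}\int U_jf_Ie^{-\nu U}d\omega$. Integrating by parts along $H_i$ and using \eqref{HU} gives $w_{i-1}-w_i=e_i$. Since $\sum_ie_i=0$, it follows that
\begin{align*}
w_{k-1}=w_{-1}+\sum_{i\geq k}e_i,\qquad-\frac{\nu J_I'}{NJ_I}=\frac1N\sum_{j=0}^{N-1}w_j=w_{-1}+\frac{s(I)-s(I_0)}N.
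\end{align*}
The integral of \eqref{Lf} against the stationary measure vanishes, and with the last display this becomes
\begin{align}\label{ODE}
-\frac1NJ_I'=(\sA J)_I+\frac{s(I)-s(I_0)}{N\nu}J_I.
\end{align}
Pair \eqref{ODE} with $\varphi^N$. Both $J$ and $\varphi^N$ are positive, so the logarithmic derivative of $\langle\varphi^N,J\rangle$ is $-N\alpha+O(1/\nu)$. Hence, at fixed $N$,
\begin{align}\label{decay}
|J(\nu)|=O(\nu^Ce^{-N\alpha\nu})\quad\text{as }\nu\to\infty.
\end{align}

Now we construct a second solution. For $m\in\{m_1^*,\dots,m_k^*\}$ and $n\geq0$ let
\begin{align*}
y^m_n(\nu)=\frac1{2\pi i}\int_{\Re z=\kappa}\Gamma(z)^N\nu^{-Nz}(z/\nu)^ne^{i\pi mz}\,dz.
\end{align*}
Differentiating, and separately shifting $z$ by one, we find
\begin{align*}
-\frac1N(y_n^m)'=y^m_{n+1}+\frac n{N\nu}y^m_n,\qquad y^m_N=\sigma y^m_0.
\end{align*}
Let $Y_I$ be the minors of the $k\times N$ matrix $(y_n^m)_{m,\,0\leq n<N}$. It follows that $\nu^{s(I_0)}Y$ solves \eqref{ODE}. By Mellin inversion, $y_0^m(\nu)$ is the value at $u=\nu e^{-i\pi m/N}$ of
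\begin{align*}
\int_{x_1\cdots x_N=1,\ x_i>0}e^{-u(x_1+\dots+x_N)}\prod_{i<N}\frac{dx_i}{x_i}.
\end{align*}
Since $x_1+\dots+x_N\geq N$, this function and its derivatives are $O(e^{-N\Re u})$ for $\Re u\geq1$. So $y_n^m=O(e^{-N\nu\cos(\pi m/N)})$, and $\nu^{s(I_0)}Y$ also satisfies \eqref{decay}.

The two solutions are proportional. Indeed, take $\nu_0$ large and choose $C_0$ so that $u=\nu^{s(I_0)}Y-C_0J$ is orthogonal to $\varphi^N$ at $\nu_0$. Let $p$ and $q$ be the norms of the components of $u$ along and orthogonal to $\varphi^N$. Let $\alpha'<\alpha$ be the second largest real part in the spectrum of the normal matrix $\sA$. Then
\begin{align*}
p'\leq-N\alpha p+C(p+q)/\nu,\qquad q'\geq-N\alpha'q-C(p+q)/\nu.
\end{align*}
For $\nu_0$ large these inequalities preserve $q\geq p$, and then $q'\geq-(N\alpha'+2C/\nu)q$. This contradicts \eqref{decay} unless $u=0$. Thus $\nu^{s(I_0)}Y_{I_0}=C_0\mI$. By Andr\'eief's identity and Vandermonde's formula, applied to $\det[z_a^{\,b-1}]$ and to $\det[e^{i\pi m_b^*z_a}]$, the left side is a non-zero multiple of $\Xi$. This proves the first assertion.

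For the asymptotics choose $\kappa=\nu+\frac12$ and put
\begin{align*}
g(y)=\big(\Gamma(\kappa+iy)\,\nu^{-iy}/\Gamma(\kappa)\big)^N.
\end{align*}
By Stirling's formula $g(y)\to e^{-\beta^2y^2/2}$. The product formula for $\Gamma$ gives
\begin{align*}
|g(y)|=\prod_{n\geq0}\Big(1+\frac{y^2}{(\kappa+n)^2}\Big)^{-N/2}\leq\exp\Big(-\frac N4\min\big(y^2/\kappa,|y|\big)\Big).
\end{align*}
So dominated convergence applies to the integral of any function of polynomial growth against $S(y)\prod_ag(y_a)\,dy$. The total mass has a positive limit, and in particular $C_0\neq0$ for large $N$. Write $[\,\cdot\,]$ for the normalized integral against this complex weight. Differentiating $\Xi$ at fixed $\kappa$ turns \eqref{gamma} into
\begin{align}\label{gamma_y}
N^2(\gamma-k)=\beta^4\nu\Big[\sum_aiy_a\Big].
\end{align}
The function $S$ is unchanged when all the $y_a$ are shifted together. Integrating by parts in that direction gives $[\sum_a(\psi(\kappa+iy_a)-\log\nu)]=0$, where $\psi=\Gamma'/\Gamma$. The expansion $\psi(w+\frac12)=\log w+\frac1{24}w^{-2}+O(|w|^{-4})$ shows that, uniformly in real $y$,
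\begin{align*}
\psi(\kappa+iy)-\log\nu=\frac{iy}\nu+\frac{y^2}{2\nu^2}+\frac1{24\nu^2}+O\Big(\frac{1+|y|^3}{\nu^3}\Big).
\end{align*}
Therefore
\begin{align}\label{iy}
\nu\Big[\sum_aiy_a\Big]=-\frac12\Big[\sum_ay_a^2\Big]-\frac k{24}+O(1/\nu).
\end{align}

It remains to find the second moment under the limiting weight. By Andr\'eief's identity again, $\int S(y)e^{-\beta^2|y|^2/2}dy$ is a constant multiple of
\begin{align*}
\det\Big[\int y^{a-1}e^{-\beta^2y^2/2+\pi m_b^*y}\,dy\Big]=\mathrm{const}\cdot\beta^{-k^2}\exp\Big(\frac{\pi^2(k^3-k)}{6\beta^2}\Big).
\end{align*}
Here we used that the $(a,b)$ entry is $\sqrt{2\pi}\,\beta^{-1}e^{(\pi m_b^*)^2/(2\beta^2)}$ times a monic polynomial of degree $a-1$ in $\pi m_b^*/\beta^2$. Differentiating the logarithm in $\beta^2$ gives
\begin{align*}
\Big[\sum_ay_a^2\Big]\to\frac{k^2}{\beta^2}+\frac{\pi^2(k^3-k)}{3\beta^4}.
\end{align*}
Substituting this in \eqref{iy} and \eqref{gamma_y} completes the proof.
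\end{proof}

\subsection{The Free Energy of Non-Intersecting Continuum Polymers}

We now interchange the limits $N\to\infty$ and $t\to\infty$. Let $\varphi$ be the positive unit vector in $L^2(\mC)$ proportional to $\prod_{a<b}\sin(\pi(x_b-x_a)/L)$.

\begin{theorem}\label{polymers}
Let $\Lambda_k$ be given by \eqref{free_energy}. Then $t^{-1}\log\|K^\sigma_t\|\to\Lambda_k$ almost surely and in $L^1$. Moreover, for every $\epsilon>0$,
\begin{align*}
\frac1t\log\langle g,K^\sigma_tf\rangle\to\Lambda_k\quad\text{in }L^1,
\end{align*}
uniformly over non-negative unit vectors $f,g\in L^2(\mC)$ with $\langle\varphi,f\rangle\geq\epsilon$ and $\langle\varphi,g\rangle\geq\epsilon$.
\end{theorem}

\begin{proof}
Drop $\sigma$ from the notation, and regard $\varphi^N$ as a positive step function of unit norm, so that $\varphi^N\to\varphi$ in $L^2(\mC)$. Put
\begin{align*}
\ell_N(t)=\E\log\|K^N_t\|,\qquad m_N(t)=\E\log\langle\varphi^N,K^N_t\varphi^N\rangle\leq\ell_N(t),
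\end{align*}
and define $\ell(t)$ and $m(t)$ likewise in the continuum. The exponent $\Lambda^N=\inf_t\ell_N(t)/t$ equals $N^2(\gamma-k)$, so it converges to $\Lambda_k$ by Theorem \ref{integral}.

For fixed $t$, the variable $\langle\varphi^N,K_t^N\varphi^N\rangle$ has mean $e^{tN^2(\alpha-k)}$, which is bounded below. By Theorem \ref{properties} and Lemma \ref{gaussian}, its reciprocal and $\|K_t^N\|$ have bounded means. The logarithms in $\ell_N$ and $m_N$ are therefore uniformly integrable, and $\ell_N(t)\to\ell(t)$, $m_N(t)\to m(t)$.

Next we bound the kernel $P_t=\E K^N_t$ of the model without noise. We claim that there are $c,C>0$ and an integer $t_0$ such that, for all large $N$,
\begin{align}\label{two_sided}
c\,\varphi^N(x)\varphi^N(y)\leq P_{t_0}(x,y)\leq C\,\varphi^N(x)\varphi^N(y).
\end{align}
Expand $P_{t_0}$ in the normalized eigenvectors of Section \ref{sec:lattice}. By Weyl's formula, the ratio of the eigenvector with labels $(m_a)$ to $\varphi^N$ is, up to a phase, a character of $U(k)$. Its modulus is at most the dimension, which is at most $\prod_{a<b}|m_a-m_b|$. The decay rate $N^2\sum_a(1-\cos(\pi m_a/N))$ of this eigenvector is at least $2\sum_am_a^2$, and it converges to $\frac12\pi^2\sum_am_a^2$. So for large $t_0$ the sum of all other terms is at most half of the leading term, uniformly in large $N$. This proves \eqref{two_sided}.

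We use time intervals of length $t_0$ as buffers. Below, $K$ and $K^{(i)}$ are independent copies of $K^N_t$, while $B,B'$ and $B^{(i)}$ are independent copies of $K^N_{t_0}$. Constants do not depend on $N$ or $t$.

First condition on the $K^{(i)}$ in
\begin{align*}
Z=\langle\varphi^N,K^{(n)}B^{(n-1)}K^{(n-1)}\cdots B^{(1)}K^{(1)}\varphi^N\rangle.
\end{align*}
As a function of the noise in the buffers, $Z$ has the form required by Lemma \ref{gaussian}. By \eqref{two_sided} its conditional mean is at least $c^{n-1}\prod_i\langle\varphi^N,K^{(i)}\varphi^N\rangle$. Its conditional second moment is at most $C^n\prod_i\|K^{(i)}\|^2$. Apply the lemma, take expectations, divide by $n$ and let $n\to\infty$. This gives
\begin{align}\label{lower}
(t+t_0)\Lambda^N\geq2m_N(t)-\ell_N(t)-C.
\end{align}
The same argument applied to $\langle g,BKB'f\rangle$ gives, for large $N$,
\begin{align}\label{general_data}
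\E\log\langle g,K^N_{t+2t_0}f\rangle\geq2m_N(t)-\ell_N(t)-C_\epsilon.
\end{align}

In the other direction, consider the $L^p(\mC^2)$ norms of the non-negative kernel of $BKB'$. By \eqref{two_sided} and Theorem \ref{properties}(i),
\begin{align*}
\E\big[\|BKB'\|_{L^1}\,\big|\,K\big]\leq C\langle\varphi^N,K\varphi^N\rangle,\qquad
\E\big[\|BKB'\|^4_{L^4}\,\big|\,K\big]\leq C\|K\|^4.
\end{align*}
The operator norm is at most $\|\cdot\|_{L^2}\leq\|\cdot\|_{L^1}^{1/3}\|\cdot\|_{L^4}^{2/3}$, so Jensen's inequality yields
\begin{align}\label{upper}
\ell_N(t+2t_0)\leq\tfrac13m_N(t)+\tfrac23\ell_N(t)+C.
\end{align}

Now let $N\to\infty$, and write $\Lambda^*=\lim\ell(t)/t$. From $\Lambda^N\leq\ell_N(t)/t$ we get $\Lambda_k\leq\Lambda^*$, so $\Lambda^*$ is finite. From \eqref{upper} and $m\leq\ell$ we get $m(t)/t\to\Lambda^*$. Then \eqref{lower} gives $\Lambda_k\geq\Lambda^*$, and Kingman's theorem proves the first assertion.

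Inequality \eqref{general_data} passes to the limit by Fatou's lemma. Hence $t^{-1}\log\langle g,K_tf\rangle$ has mean at least $\Lambda_k-o(1)$, uniformly in $f$ and $g$. It is bounded above by $t^{-1}\log\|K_t\|$, which converges to $\Lambda_k$ in $L^1$. The second assertion follows.
\end{proof}

\subsection{The Full Spectrum}

For a given real twist, positivity is available for at most half of the values of $k$. For example, Theorem \ref{polymers} gives the periodic exponents only through $\lambda_1$, $\lambda_2+\lambda_3$, $\lambda_4+\lambda_5$, and so on. To separate them we move $\zeta$ into the complex plane.

\begin{theorem}\label{main}
Let $\beta\geq0$, $L>0$ and $\zeta\in\C\setminus\{0\}$. Let $\lambda_1^0\geq\lambda_2^0\geq\cdots$ be the numbers $\Re(\log\zeta+2\pi ij)^2/(2L^2)$, $j\in\Z$, in decreasing order. Then the Lyapunov exponents \eqref{exponents} are
\begin{align*}
\lambda_n=\lambda_n^0-\frac{(2n-1)\beta^2}{2L}-\frac{\beta^4}{24},\qquad n\geq1.
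\end{align*}
\end{theorem}

\begin{proof}
Fix $k$ and write $\zeta=\sigma e^\theta$ with $|\Im\theta|\leq\pi$. The $k$ largest noise-free exponents are $\frac12\Re(\theta+i\pi m_a^*)^2$, and their sum is $\frac k2\Re\theta^2-\pi^2(k^3-k)/6$. So it is enough to prove that the limit $\Lambda(\zeta)$ in \eqref{exponents} satisfies
\begin{align}\label{goal}
\Lambda(\zeta)=\Lambda_k+\tfrac k2\Re\theta^2,
\end{align}
and then to take differences in $k$.

We begin with matrix elements. Call a function on $\mC$ \emph{elementary} if it is the indicator of $A_1\times\dots\times A_k$, where $A_1<\dots<A_k$ are disjoint dyadic intervals. For elementary $f$ and $g$ and large $t$, put
\begin{align*}
F_t(\theta)=\langle g,K_t^{\sigma e^\theta}f\rangle.
\end{align*}
The lattice version of $F_t$ is a sum of powers of $e^\theta$ with non-negative coefficients. By Lemma \ref{zeros} below, it has no zeros in the strip $|\Im\theta|<\pi$. By Theorem \ref{properties}(ii), a subsequence of the lattice versions converges to $F_t$ locally uniformly, almost surely. Hence $|F_t(\theta)|\leq F_t(\Re\theta)$, and $F_t$ is log-convex on $\R$. Since $F_t(0)>0$ by Theorem \ref{polymers}, Hurwitz's theorem shows that $F_t$ has no zeros in the strip.

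Thus $G_t=t^{-1}\log F_t$ is holomorphic in the strip, and we choose the branch that is real on $\R$. Rotations fix $\varphi$, so shear invariance and the uniformity in Theorem \ref{polymers} give
\begin{align}\label{G_limit}
G_t(\theta)\to\Lambda_k+\tfrac k2\theta^2\quad\text{in probability}
\end{align}
for real $\theta$. Every sequence of times has a subsequence along which this holds almost surely for all rational $\theta$. Along that subsequence $G_t(0)$ is bounded, and $\Re G_t$ is bounded above on bounded subsets of the strip. So the $G_t$ form a normal family, and by Vitali's theorem \eqref{G_limit} holds throughout the strip.

Next we pass to the norm, still with $|\Im\theta|<\pi$. We omit $\zeta$ from the notation. Matrix elements are bounded by the norm, so \eqref{G_limit} gives the inequality $\geq$ in \eqref{goal}. In particular $\Lambda(\zeta)$ is finite. For the other inequality consider
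\begin{align*}
X_t=\log\frac{\|K_{t-1,t}\|\,\|K_{1,t-1}\|\,\|K_{0,1}\|}{\|K_t\|}\geq0.
\end{align*}
With $\ell(t)=\E\log\|K_t\|$ we have $\E X_t=2\ell(1)+\ell(t-2)-\ell(t)$. These numbers have bounded Ces\`aro means, so $\E X_t$ is bounded along some sequence of times. Let $\Pi$ be the projection onto the span of the elementary functions made from intervals of length $2^{-n}$. Then
\begin{align*}
\frac{\|K_t-\Pi K_t\Pi\|}{\|K_t\|}\leq e^{X_t}\left(\frac{\|(1-\Pi)K_{t-1,t}\|}{\|K_{t-1,t}\|}+\frac{\|K_{0,1}(1-\Pi)\|}{\|K_{0,1}\|}\right).
\end{align*}
The laws of the two ratios on the right do not depend on $t$, and the ratios tend to zero as $n\to\infty$ because the operators are compact. So we can fix $n$ such that, along our sequence of times, $\|K_t\|\leq2\|\Pi K_t\Pi\|$ with probability at least $1/2$. The right side is controlled by finitely many elementary matrix elements, and \eqref{G_limit} gives the inequality $\leq$ in \eqref{goal}.

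There remains the ray $|\Im\theta|=\pi$, for which we use subharmonicity as in \cite{CS}. The operator $K_t^\zeta$ is holomorphic in $\zeta$, so $t^{-1}\E\log\|K_t^\zeta\|$ is subharmonic on $\C\setminus\{0\}$. Along $t=2^j$ these functions decrease to $\Lambda(\zeta)$, which is therefore subharmonic as well. A subharmonic function is, at every point, the limit of its averages over shrinking discs. The right side of \eqref{goal} is a continuous function of $\zeta$ that agrees with $\Lambda(\zeta)$ off the ray. Hence the two agree on the ray.
\end{proof}

The following lemma is a form of the real-rootedness of totally positive loops \cite{LP}. We prove it by adapting the sign-counting function of Mallet-Paret and Smith \cite{MPS} to complex sequences.

\begin{lemma}\label{zeros}
Let $f$ and $g$ be elementary, and let $N$ be so large that each of their intervals contains at least two cells. If $(-1)^k\zeta\notin(0,\infty)$, then $\langle g,K_t^{\zeta,N}f\rangle\neq0$ for every integer $t\geq1$.
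\end{lemma}

\begin{proof}
Let $u$ be a non-zero complex sequence with $u_{j+N}=\zeta u_j$. Discard its zero terms, and let $\Theta(u)$ be the sum over one period of the angles, taken in $[0,\pi]$, between consecutive terms. Deleting terms cannot increase this sum. It follows that $\Theta$ is lower semicontinuous.

Replacing $u_j$ by $u_j+\epsilon u_{j+1}$ with $\epsilon>0$, for all $j$ in one residue class, does not increase $\Theta$. Indeed, the new term can be inserted between $u_j$ and $u_{j+1}$ without changing the sum, and the old term can then be deleted. Now divide the solution of \eqref{scaled_lattice} by the positive factors $\exp(\beta\sqrt NB_j(r)-(N^2+\beta^2N/2)r)$. This leaves all angles unchanged and turns the equation into
\begin{align}\label{cyclic}
\tilde u_j'=a_j(r)\,\tilde u_{j+1},
\end{align}
with continuous positive coefficients that are periodic in $j$. The flow of \eqref{cyclic} is a limit of compositions of the steps just described. So $\Theta(u(r))\leq\Theta(u(0))$ for all $r\geq0$.

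Let $A_i$ and $A_i'$ be the intervals of $f$ and $g$, and suppose that $\langle g,K_t^{\zeta,N}f\rangle$ vanishes. This number is the determinant of the matrix $\langle\mathbf 1_{A_i'},T_t^{\zeta,N}\mathbf 1_{A_j}\rangle$. So there is non-zero initial data $u(0)=\sum_jb_j\mathbf 1_{A_j}$ such that $u(t)$ sums to zero over each $A_i'$. Initially at most $k$ angles are non-zero. All $k$ can equal $\pi$ only if the ratios $b_2/b_1,\dots,b_k/b_{k-1},\zeta b_1/b_k$ are negative, and their product is $\zeta$. Our hypothesis excludes this, so $\Theta(u(0))<k\pi$.

We claim that, as $\epsilon\downarrow0$, the cells of each $A_i'$ contribute at least $\pi-o(1)$ to $\Theta(u(t-\epsilon))$. If $u(t)$ does not vanish identically on $A_i'$, its non-zero terms there sum to zero and cannot lie in an open half-plane. Their angles then add up to at least $\pi$, and the claim follows by continuity. Otherwise take adjacent cells $j$ and $j+1$ in $A_i'$. The flow is invertible, so there is a least $d\geq2$ with $u_{j+d}(t)\neq0$. Integrating \eqref{cyclic} backwards shows that, for $0\leq l\leq d$, the term $u_{j+l}(t-\epsilon)$ is asymptotic to a positive multiple of $(-\epsilon)^{d-l}u_{j+d}(t)$. So the angle between terms $j$ and $j+1$ tends to $\pi$, which proves the claim.

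Summing over $i$ gives $\liminf_{\epsilon\downarrow0}\Theta(u(t-\epsilon))\geq k\pi>\Theta(u(0))$, a contradiction.
\end{proof}

\section{Consequences and Generalizations}

\subsection{Polymers at Positive Density}

After the limit $t\to\infty$ has been taken, let $k,L\to\infty$ with $k/L\to\rho$. Theorem \ref{polymers} gives the free energy per unit area,
\begin{align*}
\frac{\Lambda_k}L\to-\frac{\pi^2\rho^3}6-\frac{\beta^2\rho^2}2-\frac{\beta^4\rho}{24},
\end{align*}
which is the formula of Emig and Kardar \cite{EK}. The cubic term is the entropic repulsion between lines. The quadratic term is the repulsion caused by disorder, and it dominates at low density, as predicted in \cite{KN}.

Equivalently, Theorem \ref{main} gives the integrated density of Lyapunov exponents:
\begin{align*}
\lim_{L\to\infty}\frac1L\#\{n:\lambda_n\geq-E\}=\frac1{\pi^2}\left(\sqrt{\beta^4+2\pi^2\big(E-\beta^4/24\big)_+}-\beta^2\right).
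\end{align*}
This is also the density of lines at chemical potential $E$. Without disorder it has a square root singularity at the edge of the spectrum. For every $\beta>0$ it vanishes linearly instead, with slope $1/\beta^2$.

\subsection{Synchronization of the KPZ Equation}

For periodic boundary conditions Theorem \ref{main} shows that all exponents are simple when $\beta>0$, and that
\begin{align*}
\lambda_1-\lambda_2=\frac{2\pi^2}{L^2}+\frac{\beta^2}L.
\end{align*}
This is the exact almost sure rate of decay of the ratio of the two largest singular values of the transfer operator. Let $\mZ$ and $\tilde\mZ$ be two solutions with the same noise and non-zero, non-negative initial data in $L^2$, so that their logarithms are Hopf-Cole solutions of the KPZ equation. The sine of the angle between them is $\|\mZ_t\wedge\tilde\mZ_t\|/(\|\mZ_t\|\,\|\tilde\mZ_t\|)$. By Theorems \ref{polymers} and \ref{main} it is at most $\exp(-(\lambda_1-\lambda_2)t+o(t))$, in probability. On a large circle the gap is of order $1/L$, much larger than the gap $2\pi^2/L^2$ of the heat equation.

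\subsection{A Formal Expression for the Continuum Stationary Measure}

Our proofs use the stationary measure only on the lattice. We close with a description of its continuum limit, which is formal and is not used above. A totally positive $k$-plane of functions is formally the kernel of an operator $\partial^k-u_1\partial^{k-1}+u_2\partial^{k-2}-\cdots$, the continuum version of \eqref{recurrence}. Expanding $U$ to second order in $1/N$ turns $e^{-\nu U}$ into
\begin{align*}
\exp\left\{-\frac1{\beta^2}\int_0^L\big(\tfrac12u_1^2-u_2\big)\,dx\right\}.
\end{align*}
For $k=1$ this is the Brownian bridge law of $\log\mZ$. For $k=2$, let $h$ be the logarithm of the Wronskian of two solutions and let $f$ be their ratio. The weight becomes
\begin{align*}
\exp\left\{-\frac1{4\beta^2}\int_0^L(h')^2\,dx+\frac1{2\beta^2}\int_0^L\operatorname{Sch}(f)\,dx\right\},
\end{align*}
where $\operatorname{Sch}$ is the Schwarzian derivative. The stationary state of two non-intersecting continuum polymers should therefore consist of a Brownian bridge and an independent sample of the Schwarzian field theory constructed in \cite{BLW}. We have not proved this.

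\end{document}
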